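# The equivariant Tamagawa number conjecture over imaginary quadratic fields at all primes, and the vanishing of the two-variable μ-invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finite abelian extension of an imaginary quadratic field $K$. For every prime $p$, including the inert and ramified ones, we prove that the class groups of $F$ along the $\mathbb Z_p^2$-extension of $K$ have $\mu$-invariant zero. We deduce the equivariant main conjecture for all $p$, and the equivariant Tamagawa number conjecture for $(h^0(\operatorname{Spec}F)(j),\mathbb Z[\operatorname{Gal}(F/K)])$ for all $j\le 0$, with no prime excluded.

## 1. Introduction

Let $K\subset\mathbb C$ be an imaginary quadratic field, $F/K$ a finite abelian extension with group $G$, and $p$ a prime. Let $K_\infty$ be the $\mathbb Z_p^2$-extension of $K$. Write $\mathrm{ETNC}_p(F/K,j)$ for the $p$-part of the equivariant Tamagawa number conjecture [BF] for $(h^0(\operatorname{Spec}F)(j),\mathbb Z[G])$.

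### Previous results

* Johnson-Leung [JL] proved $\mathrm{ETNC}_p(F/K,j)$ for $j<0$ when $p\nmid 6$ splits in $K$. She used her work with Kings [JLK], which reduces the equivariant main conjecture to the conjectural vanishing of a two-variable $\mu$-invariant.
* Bullach and Hofer [BH], extending work of Bley [Bl], proved the case $j=0$ for split $p$. For non-split $p$ they proved it if $p\nmid[F:K]$ or if the $\mu$-invariant vanishes.
* The strongest result is due to Bullach and Burns [BB]: $\mathrm{ETNC}_p(F/K,j)$ holds for all $j\le0$ and all $p>3$. Their method bypasses the $\mu$-invariant and does not show that it vanishes.

For split $p$, the vanishing of $\mu$ is due to Gillard [Gi] and Schneps [Sc] when $p>3$, and to Oukhaba and Viguié [OV] when $p=2,3$. For non-split $p$ only special cases were known. These include cases that reduce to the Ferrero–Washington theorem, and certain components at inert primes treated by Burungale, He, Kobayashi and Ota [BHKO].

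### New results

**Theorem A.** *For every finite abelian extension $F/K$ and every integer $j\le 0$, the equivariant Tamagawa number conjecture holds for $(h^0(\operatorname{Spec}F)(j),\mathbb Z[G])$. That is, $\mathrm{ETNC}_p(F/K,j)$ holds for every prime $p$.*

This settles the primes $2$ and $3$ left open by [BB], whatever their decomposition in $K$. The proof treats all primes at once and is independent of [BB]. It rests on the next theorem, which is new at every non-split prime.

For an abelian extension $M/K$, let $X(M)$ be the inverse limit, under norms, of the $p$-parts of the class groups of the finite subextensions of $M/K$.

**Theorem B.** *For every finite abelian extension $F/K$ and every prime $p$:*

1. *$X(FK_\infty)$ has $\mu$-invariant zero over $\mathbb Z_p[[\operatorname{Gal}(FK_\infty/F)]]$.*
2. *For all but finitely many $\mathbb Z_p$-extensions $K'/K$, Iwasawa's invariant $\mu(FK'/F)$ is zero.*

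Part 2 does not decide whether the cyclotomic extension is among the exceptions.

**Theorem C.** *The equivariant two-variable main conjecture of [JLK] and [JL, §4] holds for every prime $p$.*

The precise statement is Theorem 5.3.

### Method

The key step is Theorem 4.1, which says that certain conjugates of an elliptic unit are independent modulo $p$-th powers. We adapt Sinnott's method [Si], which Gillard and Schneps applied to Katz's $p$-adic $L$-function on an ordinary elliptic curve. That $L$-function is not available at non-split primes. We work instead with the logarithmic derivative modulo $p$ of the unit itself, and we prove the required rigidity lemma for supersingular curves too.

The passage from $\mu=0$ to Theorem C follows the strategy of [BG] and [JLK]. The descent to $j<0$ uses Deninger's elements, as in [JL]. To control powers of $2$ and $3$, we first prove the conjecture up to a single scalar, and then determine that scalar from the known case $F=K$. For $j=0$ we use the descent of [BH].

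## 2. Notation and quoted results

Put $\mathcal O=\mathcal O_K$. Let $K(\mathfrak m)$ be the ray class field modulo $\mathfrak m$, let $\sigma_{\mathfrak b}$ be the arithmetic Artin symbol, and let $\kappa$ be the $p$-adic cyclotomic character.

Fix an integer $N_0\ge5$ prime to $p$, a multiple $N$ of $pN_0$, and an integer $c>1$ prime to $6N$. Every $F$ lies in $K(N)$ for some such $N$. Call an ideal $\mathfrak m$ *admissible* if it is divisible by $N_0$ and divides a power of $N$. For such $\mathfrak m$, the map $\mathcal O^\times\to(\mathcal O/\mathfrak m)^\times$ is injective.

### 2.1. Elliptic units

The following facts are in [Ka, Prop. 1.3 and §§15.3–15.5] and [dS, Ch. II].

A *CM pair of modulus $\mathfrak m$* is a pair $(E,y)$, where $E$ is an elliptic curve with normalised complex multiplication by $\mathcal O$ and $y$ is a point with annihilator $\mathfrak m$. Let $\mathfrak m$ be admissible.

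* A CM pair $(E,y)$ of modulus $\mathfrak m$ over $\mathbb C$ has a unique model over $K(\mathfrak m)$.
* A point of $E$ with annihilator $\mathfrak m'\subset\mathfrak m$ generates $K(\mathfrak m')$ over $K(\mathfrak m)$.
* For an integral ideal $\mathfrak b$ prime to $\mathfrak m$,
$$(E,y)^{\sigma_{\mathfrak b}}\cong(E/E[\mathfrak b],\,y).\tag{2.1}$$

An elliptic curve $E$ over any base carries Kato's unit $\theta={}_c\theta_E$ on $E\smallsetminus E[c]$. It has divisor $c^2(0)-E[c]$. It is compatible with base change and with norms along isogenies of degree prime to $c$. Hence $\theta(y)\in K(\mathfrak m)^\times$, and for $\mathfrak b\subset\mathcal O$ and $b\in\mathcal O$ prime to $c\mathfrak m$,
$$\sigma_{\mathfrak b}\,\theta(y)=\prod_{T\in E[\mathfrak b]}\theta(y+T),\qquad \sigma_{(b)}\,\theta(y)=\theta(by).\tag{2.2}$$

Put $z_{\mathfrak m}={}_c\theta_{\mathbb C/\mathfrak m}(1)$. This is a unit outside $\mathfrak m$. If $\mathfrak m\mid\mathfrak m'$ and the two ideals have the same prime divisors, the norm of $z_{\mathfrak m'}$ is $z_{\mathfrak m}$.

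### 2.2. Iwasawa cohomology

Put
$$F_n=K(Np^n),\qquad F_\infty=\bigcup_nF_n,\qquad \mathcal G=\operatorname{Gal}(F_\infty/K),\qquad\Lambda=\mathbb Z_p[[\mathcal G]].$$
Let $\Delta$ be the torsion subgroup of $\mathcal G$; its order may be divisible by $p$. Fix a splitting $\mathcal G=\Delta\times\Gamma$, so that $\Gamma\cong\operatorname{Gal}(K_\infty/K)\cong\mathbb Z_p^2$.

Let $\mathbb T$ be the module $\Lambda$ on which $\sigma\in\operatorname{Gal}(\overline K/K)$ acts by $\kappa(\sigma)\sigma^{-1}$. For a $\Lambda$-algebra $R$, put
$$C=R\Gamma(\mathcal O[1/N],\mathbb T),\qquad C_R=C\otimes^{\mathbb L}_\Lambda R .$$
Since $K$ has no real place, $C$ is perfect and acyclic outside degrees $1$ and $2$, also when $p=2$. If $R$ is a quotient of $\Lambda$, then $C_R=R\Gamma(\mathcal O[1/N],\mathbb T\otimes_\Lambda R)$ [FK, Prop. 1.6.5]. By Shapiro's lemma,
$$H^i(C)=\varprojlim_n H^i(\mathcal O_{F_n}[1/N],\mathbb Z_p(1)).$$

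Define
$$\mathbf z=(z_{Np^n})_n\in H^1(C),\qquad \nu=c^2-\sigma_{(c)}\in\Lambda .$$
Since $\kappa(\sigma_{(c)})=c^2$ has infinite order, $\sigma_{(c)}$ has non-trivial image in $\Gamma$. So $\nu$ is a non-zero-divisor, and it lies in no height one prime containing $p$.

For a character $\chi:\Delta\to\overline{\mathbb Q}_p^\times$, let $\Lambda_\chi=\mathbb Z_p[\chi][[\Gamma]]$ be the corresponding quotient of $\Lambda$, with fraction field $Q_\chi$. The following character-wise main conjecture is known unconditionally for all $p$.

**Theorem 2.1** (Johnson-Leung and Kings, the "$\Lambda$-main conjecture" of [JLK, §5]; see also [BuF, §4.2]). *For every $\chi$, the cohomology of $C_{Q_\chi}$ is a line in degree $1$, spanned by $\mathbf z$. Inside this line,*
$$\operatorname{Det}^{-1}_{\Lambda_\chi}C_{\Lambda_\chi}=\Lambda_\chi\cdot\nu^{-1}\mathbf z .$$

## 3. A rigidity lemma

Fix a prime $\mathfrak p\mid p$ of $K$, and put $k=\overline{\mathbb F}_p$.

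**Lemma 3.1.** *Let $E/k$ be an elliptic curve, ordinary or supersingular, with an embedding $\mathcal O\subset\operatorname{End}(E)$. Suppose that the action of $\mathcal O$ on the formal group $\widehat E=\operatorname{Spf}k[[t]]$ extends to a ring homomorphism $\mathcal O_{\mathfrak p}\to\operatorname{End}(\widehat E)$, $u\mapsto[u]$.*

*Let $u_1=1$, and let $u_2,\dots,u_m\in\mathcal O_{\mathfrak p}^\times$ lie outside $K$. Let $R_1,\dots,R_m\in k(E)$ be regular at $0$, and suppose that*
$$\sum_{i=1}^mR_i([u_i]t)=0\quad\text{in }k[[t]].$$
*Then $R_1$ is constant.*

*Proof.* Let $\iota:\operatorname{Spec}k[[t]]\to E^m$ have components $[u_i]t$. Let $A$ be its scheme-theoretic image, an integral closed subscheme containing $0$.

We first show that $A$ is an abelian subvariety. For an affine neighbourhood $U$ of $0$ in $A$, the ring $k[U]$ injects into $k[[t]]$. So $k[U\times U]$ injects into $k[[s]]\otimes_kk[[t]]\subset k[[s,t]]$, and the map
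$$(\iota(s),\iota(t)):\operatorname{Spec}k[[s,t]]\to A\times A$$
is dominant. The difference $\iota(s)-\iota(t)=\iota(s-_{\widehat E}t)$ factors through $A$. Hence $A-A\subset A$, as required.

The projections $\pi_i:A\to E$ are non-zero homomorphisms, hence surjective. Since $k(A)$ embeds in $k((t))$, we have
$$\sum_iR_i\circ\pi_i=0\quad\text{in }k(A).$$

Suppose that $R_1$ has a pole $x$. Let $D$ be an irreducible component of $\pi_1^{-1}(x)$, with its reduced structure. It is a prime divisor, and a translate of the abelian subvariety $A_1=(\ker\pi_1)^0_{\rm red}$.

The function $R_1\circ\pi_1$ has a pole along $D$, so $R_i\circ\pi_i$ does too for some $i\ge2$. Then $\pi_i(D)$ is a single point, so $\pi_i(A_1)=0$. Thus $\pi_1$ and $\pi_i$ induce isogenies $\varphi_1,\varphi_i:A/A_1\to E$. Put $n=\deg\varphi_1$ and $\beta=\varphi_i\circ\varphi_1^\vee\in\operatorname{End}(E)$. Then $n\pi_i=\beta\pi_1$, and composing with $\iota$ gives
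$$[nu_i]=\beta\quad\text{in }\operatorname{End}(\widehat E).$$

The map $\operatorname{End}(E)\to\operatorname{End}(\widehat E)$ is injective, so $\beta$ commutes with $\mathcal O$. The algebra $\operatorname{End}(E)\otimes\mathbb Q$ is either $K$ or a quaternion algebra, and in both cases $K$ is its own centraliser. Hence $\beta\in\mathcal O$.

The map $\mathcal O_{\mathfrak p}\to\operatorname{End}(\widehat E)$ is injective, because its kernel is an ideal containing no power of $p$. Therefore $u_i=\beta/n\in K$, a contradiction. ∎

## 4. Elliptic units modulo $p$-th powers

Choose $a$ so large that $\Delta$ acts faithfully on $K(Np^a)$. Let $\mathfrak f$ be the prime-to-$\mathfrak p$ part of the ideal $(Np^a)$, and put
$$H=K(\mathfrak f),\qquad H_\infty=K(\mathfrak f\mathfrak p^\infty)\subset F_\infty .$$
Then $\mathfrak f$ is admissible and $\Delta$ acts faithfully on $H_\infty$. Choose $h\ge1$ and $\pi\in\mathcal O$ with $\mathfrak p^h=(\pi)$ and $\pi\equiv1\pmod{\mathfrak f}$. Put
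$$H_n=K(\mathfrak f\pi^n),\qquad w_n=z_{\mathfrak f\pi^n}\in H_n^\times .$$

**Theorem 4.1.** *For all large $n$, the elements $\delta(w_n)$, $\delta\in\Delta$, are linearly independent over $\mathbb F_p$ in $H_n^\times/H_n^{\times p}$.*

*Proof.* Suppose not. There are only finitely many possible relations, so one of them holds for infinitely many $n$. After translating it by an element of $\Delta$, we obtain integers $a_\delta$, with $p\nmid a_1$, such that
$$\prod_{\delta\in\Delta}\delta(w_n)^{a_\delta}\in H_n^{\times p}\quad\text{for infinitely many }n.\tag{4.1}$$

**Step 1: the conjugates of $w_n$ as values of fixed functions.** Let $(E,\alpha)$ be the model of $(\mathbb C/\mathfrak f,1)$ over $H$. The point $P_n=\pi^{-n}-1\in\mathbb C/\mathfrak f$ has annihilator $(\pi^n)$. Division by $\pi^n$ identifies $(\mathbb C/\mathfrak f\pi^n,1)$ with $(E,\alpha+P_n)$. Therefore
$$w_n=\theta(\alpha+P_n),\qquad H_n=H(P_n).$$

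Class field theory gives an isomorphism $\mathcal O_{\mathfrak p}^\times\to\operatorname{Gal}(H_\infty/H)$, $u\mapsto\tau_u$, such that $\tau_b=\sigma_{(b)}$ whenever $b\in\mathcal O$ is prime to $\mathfrak p$ and $b\equiv1\pmod{\mathfrak f}$. Applying (2.2) with $b\equiv1\pmod{c\mathfrak f}$ and $b\equiv u\pmod{\pi^n}$ gives
$$\tau_u(w_n)=\theta(\alpha+uP_n).$$

For each $\delta\in\Delta$, choose an integral ideal $\mathfrak b_\delta$ prime to $cN$ and a unit $v_\delta\in\mathcal O_{\mathfrak p}^\times$ such that
$$\delta=\sigma_{\mathfrak b_\delta}\tau_{v_\delta}\quad\text{on }H_\infty .$$
For $\delta=1$ take $\mathfrak b_1=\mathcal O$ and $v_1=1$. Let $\Delta_0$ be the set of $\delta$ with $v_\delta\in K$.

Let $\delta\in\Delta_0$, and put $m=\#\Delta$. From $\delta^m=1$ we get $\sigma_{\mathfrak b_\delta}^m=\tau_{v_\delta}^{-m}$. This automorphism is trivial on $H$, so $\mathfrak b_\delta^m=(b)$ with $b\equiv1\pmod{\mathfrak f}$. The injectivity of $\tau$ gives $b=v_\delta^{-m}$. By unique factorisation of ideals,
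$$\mathfrak b_\delta=(b_\delta),\qquad\text{where } b_\delta:=v_\delta^{-1}\in\mathcal O.$$
If $b_\delta\equiv1\pmod{\mathfrak f}$, then $\delta=\tau_{b_\delta}\tau_{v_\delta}$ is trivial on $H_\infty$, so $\delta=1$. Thus
$$b_\delta\not\equiv1\pmod{\mathfrak f}\quad\text{for }\delta\in\Delta_0\smallsetminus\{1\}.\tag{4.2}$$

Define rational functions $f_\delta$ on $E$ and units $u_\delta\in\mathcal O_{\mathfrak p}^\times$ by
$$\begin{aligned}
f_\delta(x)&=\theta(x+b_\delta\alpha),& u_\delta&=1&&\text{if }\delta\in\Delta_0,\\
f_\delta(x)&=\prod_{T\in E[\mathfrak b_\delta]}\theta(x+\alpha+T),& u_\delta&=v_\delta\notin K&&\text{if }\delta\notin\Delta_0 .
\end{aligned}$$
In both cases (2.2) gives, for all $n$,
$$\delta(w_n)=f_\delta(u_\delta P_n).\tag{4.3}$$

**Step 2: reduction modulo $\mathfrak p$.** Let $W$ be the ring of integers of the completed maximal unramified extension of $K_{\mathfrak p}$. Its residue field is $k$. Embed $\overline K$ over $K$ in an algebraic closure of $W[1/p]$. Then $H\subset W[1/p]$, since $\mathfrak p\nmid\mathfrak f$.

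The curve $E$ has potentially good reduction, and $E[N_0]\subset\mathcal O\alpha$ is rational over $H$. So $E$ has good reduction over $W$. Let $\widetilde E$ be its special fibre.

For $\mathfrak a$ prime to $\mathfrak p$, the group scheme $E[\mathfrak a]$ is étale over $W$. Its points are therefore defined over $W$ and inject into $\widetilde E(k)$. In particular, none of the points $b_\delta\alpha$ and $\alpha+T$ above reduces into $\widetilde E[c]$. So, for a formal parameter $t$ at the origin, each $f_\delta$ has an expansion in $W[[t]]^\times$.

The formal group $\widehat E$ is a relative Lubin–Tate group for $K_{\mathfrak p}$, whether $p$ is split, inert or ramified [dS, II.1.10]. We use two consequences:

* $\mathcal O_{\mathfrak p}$ acts on $\widehat E$, with $[u]t=ut+\cdots$.
* The point $P_n$ lies in $\widehat E$, and $t_n=t(P_n)$ is a root of an Eisenstein polynomial over $W$ of degree $e_n=\#(\mathcal O/\pi^n)^\times$.

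So $W[t_n]$ is a discrete valuation ring whose fraction field contains $H_n$, and
$$W[t_n]/\mathfrak pW[t_n]=k[t]/(t^{e_n}).$$

Put
$$g(t)=\prod_\delta f_\delta([u_\delta]t)^{a_\delta}\in W[[t]]^\times,$$
and let $\bar g\in k[[t]]^\times$ be its reduction. By (4.1) and (4.3), the unit $g(t_n)$ is a $p$-th power in $W[t_n]$ for infinitely many $n$. For these $n$, the series $\bar g$ is congruent to a $p$-th power modulo $t^{e_n}$. Its derivative is then divisible by $t^{e_n-1}$. Since $e_n\to\infty$, we conclude that $d\bar g=0$.

**Step 3: a residue computation.** Let $\omega\ne0$ be an invariant differential on $\widetilde E$. Write $d\log\bar f_\delta=R_\delta\,\omega$, where $R_\delta\in k(\widetilde E)$ is regular at $0$. Since $[u]^*\omega=\bar u\,\omega$, the identity $d\log\bar g=0$ reads
$$R(t)+\sum_{\delta\notin\Delta_0}a_\delta\bar u_\delta\,R_\delta([u_\delta]t)=0,\qquad\text{where } R=\sum_{\delta\in\Delta_0}a_\delta R_\delta .$$
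By Lemma 3.1, $R$ is constant. So the differential
$$R\,\omega=\sum_{\delta\in\Delta_0}a_\delta\,d\log\theta(x+b_\delta\alpha)$$
is regular on $\widetilde E$.

Choose $0\ne T\in\widetilde E[c]$ and put $x_0=T-\alpha$. The function $\theta(x+\alpha)$ has a simple pole at $x_0$. For $\delta\in\Delta_0\smallsetminus\{1\}$, the point $(b_\delta-1)\alpha$ is a non-zero $\mathfrak f$-torsion point of $\widetilde E$, by (4.2). Hence $x_0+b_\delta\alpha\notin\widetilde E[c]$, and $\theta(x+b_\delta\alpha)$ is a unit at $x_0$.

The residue of $R\,\omega$ at $x_0$ is therefore $-a_1$, which is non-zero in $k$. This is a contradiction. ∎

## 5. The main conjecture and the μ-invariant

Let $\mathfrak q$ be a height one prime of $\Lambda$ containing $p$. There is a character $\chi$ of $\Delta$, of order prime to $p$, such that
$$\Omega:=\Lambda/\mathfrak q=\Lambda_\chi/p=k_\chi[[\Gamma]],$$
where $k_\chi$ is the residue field of $\mathbb Z_p[\chi]$. Let $\mathcal K$ be the fraction field of $\Omega$.

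**Lemma 5.1.** *We have $H^0(C_{\mathcal K})=0$, and the image of $\mathbf z$ in $H^1(C_{\mathcal K})$ is non-zero.*

*Proof.* Multiplication by $\sum_\delta\chi(\delta)^{-1}\delta$ defines a $\Lambda$-linear map $\Omega\to k_\chi[\operatorname{Gal}(H_n/K)]$. By Shapiro's lemma and Kummer theory, it induces a map
$$H^1(C_\Omega)\longrightarrow k_\chi\otimes_{\mathbb F_p}H_n^\times/H_n^{\times p}.$$
For large $n$ we have $N\mid\mathfrak f\pi^n$. The norm relations then show that $\mathbf z$ maps to $\sum_\delta\chi(\delta)^{-1}\otimes\delta(w_n)$, which is non-zero by Theorem 4.1. So $\mathbf z\ne0$ in $H^1(C_\Omega)$.

Since $\Gamma$ is pro-$p$, we have $\kappa\equiv1\pmod p$ on $\Gamma$. So $\gamma\in\Gamma$ acts on $\mathbb T\otimes\Omega$ as multiplication by $\gamma^{-1}$. For any $f\in\Omega$, a Galois-invariant element of $\mathbb T\otimes\Omega/f$ is therefore killed by the maximal ideal of $\Omega$. As $\Omega$ is regular of dimension two, $\Omega/f$ is zero or has positive depth. Hence $H^0(C_{\Omega/f})=0$.

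The case $f=0$ gives the first assertion. For $f\neq0$, the group $H^0(C_{\Omega/f})$ surjects onto the $f$-torsion of $H^1(C_\Omega)$. So $H^1(C_\Omega)$ is torsion-free, and $\mathbf z$ remains non-zero over $\mathcal K$. ∎

**Proposition 5.2.** *We have $H^2(C)_{\mathfrak q}=0$, and $H^1(C)_{\mathfrak q}$ is free over $\Lambda_{\mathfrak q}$ with basis $\mathbf z$.*

*Proof.* Let $V=(\Lambda_\chi)_{(p)}$. This is a discrete valuation ring with uniformiser $p$ and residue field $\mathcal K$.

Since $H^0(C_{\mathcal K})=0$, the module $H^1(C_V)$ is torsion-free. By Theorem 2.1 it has rank one, and $H^2(C_V)$ has finite length, say $\ell$. By Lemma 5.1, $\mathbf z$ is not divisible by $p$ in $H^1(C_V)$, so it is a basis. Thus
$$\operatorname{Det}_V^{-1}C_V=p^{\ell}\,V\mathbf z .$$
As $\nu\in V^\times$, Theorem 2.1 forces $\ell=0$.

It follows that the cohomology of $C_{\mathcal K}$ is a line in degree $1$, spanned by $\mathbf z$. Now $\mathcal K$ is also the residue field of $\Lambda_{\mathfrak q}$. So a minimal free complex representing $C_{\Lambda_{\mathfrak q}}$ consists of one module of rank one, in degree $1$. By Nakayama's lemma, $\mathbf z$ is a basis of it. ∎

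Let $Q$ be the total ring of fractions of $\Lambda$. It is the product of the fields $Q_\chi$, with $\chi$ taken up to conjugacy. By Theorem 2.1, $\operatorname{Det}^{-1}_QC_Q=H^1(C_Q)=Q\mathbf z$.

**Theorem 5.3 (Theorem C).** *Inside $H^1(C_Q)$ we have*
$$\operatorname{Det}_\Lambda^{-1}C=\Lambda\cdot\nu^{-1}\mathbf z .$$

*Proof.* The ring $\Lambda$ is semilocal, so the left side is free, say with basis $e$. Write $\nu^{-1}\mathbf z=xe$ with $x\in Q^\times$.

Since $\Lambda[1/p]=\prod_\chi\Lambda_\chi[1/p]$, Theorem 2.1 shows that $x$ is a unit at each height one prime not containing $p$. Proposition 5.2 shows that it is a unit at the other height one primes.

The ring $\Lambda$ is Cohen–Macaulay, so an element of $Q$ that is integral at every height one prime lies in $\Lambda$. Applying this to $x$ and $x^{-1}$ gives $x\in\Lambda^\times$. ∎

**Proof of Theorem B.** Let $Y$ be a finitely generated module over $\mathbb Z_p[[\mathbb Z_p^d]]$. The following are equivalent: $Y$ is torsion with $\mu=0$; $Y_{(p)}=0$; and $Y/pY$ has Krull dimension less than $d$. This property passes to submodules, quotients and extensions.

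Choose $N$ with $F\subset K(N)$. By Proposition 5.2, $H^2(C)$ is killed by some $f\in\mathbb Z_p[[\Gamma]]$ whose reduction $\bar f\in\mathbb F_p[[\Gamma]]$ is non-zero.

Let $M$ be $FK_\infty$ or $FK'$, and consider modules over $\mathbb Z_p[[\operatorname{Gal}(M/F)]]$. It is well known that $X(M)$ is finitely generated. Put
$$Y(M)=H^2(C)\otimes_\Lambda\mathbb Z_p[[\operatorname{Gal}(M/K)]]=\varprojlim_{M'}H^2(\mathcal O_{M'}[1/N],\mathbb Z_p(1)),$$
where $M'$ runs over the finite subextensions of $M/K$.

Kummer theory embeds $\operatorname{Pic}(\mathcal O_{M'}[1/N])\otimes\mathbb Z_p$ in the term indexed by $M'$. This gives a map $X(M)\to Y(M)$ with kernel $\sum_{v\mid N}X_v$, where $X_v$ is the limit of the subgroups generated by the primes above $v$.

The decomposition group of $v$ acts trivially on $X_v$. If this group is infinite, then $X_v$ is killed by $\gamma-1$ for some $1\ne\gamma\in\operatorname{Gal}(M/F)$, so $\mu(X_v)=0$. It is therefore enough to show that these decomposition groups are infinite and that $\mu(Y(M))=0$.

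*Part 1.* The decomposition groups are infinite, because $K_\infty$ contains the cyclotomic $\mathbb Z_p$-extension. The module $Y(M)/p$ is finitely generated over $\mathbb F_p[[\Gamma]]/(\bar f)$, so it has dimension at most $1$.

*Part 2.* Each $v$ has infinite decomposition group in $\Gamma$, so it splits completely in at most one $K'$. Exclude these $K'$ for $v\mid N$.

Let $\gamma\in\Gamma$ generate $\operatorname{Gal}(K_\infty/K')$ topologically. Different $K'$ give different height one primes $(\gamma-1)$ of $\mathbb F_p[[\Gamma]]$. Exclude also the finitely many $K'$ for which $\gamma-1$ divides $\bar f$.

For each remaining $K'$, some power $\gamma^{p^m}$ acts trivially on $M$. So $Y(M)/p$ is finitely generated over the finite ring $\mathbb F_p[[\Gamma]]/(\bar f,(\gamma-1)^{p^m})$, and is itself finite. ∎

## 6. Proof of Theorem A for $j<0$

Put $r=-j\ge1$.

### 6.1. The statement to be proved

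Let $F\subset K(N)$, and put $C_F(r)=R\Gamma(\mathcal O_F[1/N],\mathbb Z_p(r+1))$. This is a perfect complex over $\mathbb Z_p[G]$. By Soulé's theorem, $C_F(r)\otimes\mathbb Q_p$ has cohomology only in degree $1$, and the $p$-adic regulator is an isomorphism
$$\operatorname{ch}:K_{2r+1}(F)\otimes\mathbb Q_p\xrightarrow{\ \sim\ }H^1(C_F(r))\otimes\mathbb Q_p .$$
So $D_F:=\operatorname{Det}^{-1}_{\mathbb Z_p[G]}C_F(r)$ is a lattice in the target.

Let $\rho:K_{2r+1}(\mathbb C)\to(2\pi i)^r\mathbb R\cong\mathbb R$ be the Beilinson regulator, normalised as in the conjecture. We use only that this normalisation is independent of $F$. For $\sigma\in G$, let $\zeta_N(s,\sigma)$ be the partial zeta function formed with ideals prime to $N$. By Borel's theorem there is a unique $\eta_F\in K_{2r+1}(F)\otimes\mathbb R$ with
$$\rho(\sigma\eta_F)=\zeta_N'(-r,\sigma)\quad\text{for all }\sigma\in G .$$

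In these terms, $\mathrm{ETNC}_p(F/K,-r)$ states that
$$\eta_F\in K_{2r+1}(F)\otimes\mathbb Q\qquad\text{and}\qquad D_F=\mathbb Z_p[G]\cdot\operatorname{ch}(\eta_F).\tag{6.1}$$
This is the usual reformulation by Artin–Verdier duality (compare [JL, §§2 and 3.5]), and its validity is independent of $N$. It applies at $p=2$ as well, because $F$ is totally imaginary. Indeed, for every $p$ there is an exact triangle
$$C_F(r)\to R\operatorname{Hom}\big(R\Gamma_c(\mathcal O_F[1/N],\mathbb Z_p(-r)),\mathbb Z_p\big)[-3]\to\bigoplus_{w\mid\infty}\mathbb Z_p(r)[-2],$$
and the last module is free of rank one over $\mathbb Z_p[G]$, with basis given by $F\subset\mathbb C$.

Let $K\subset F'\subset F$. Base change for $C_F(r)$ and the definition of $\eta_F$ give
$$\operatorname{cor}_{F/F'}D_F=D_{F'},\qquad \mathrm N_{F/F'}\,\eta_F=\eta_{F'}.\tag{6.2}$$
So we may assume from now on that $F=K(N)$.

Statement (6.1) is known for the trivial extension $K/K$ and every $p$, since $K$ is abelian over $\mathbb Q$. This follows from Burns and Greither [BG] for odd $p$, and from Flach [Fl] for $p=2$.

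### 6.2. Specialising the main conjecture

Define $\phi:\Lambda\to\mathbb Z_p[G]$ by $\phi(g)=\kappa(g)^{-r}g|_F$. A basis $(\zeta_{p^n})_n$ of $\mathbb Z_p(1)$ gives an isomorphism $C\otimes^{\mathbb L}_{\Lambda,\phi}\mathbb Z_p[G]\cong C_F(r)$. Under it, $\mathbf z$ maps to the Soulé twist
$$\mathbf z(r)=\Big(\operatorname{cor}_{F_n/F}\big(z_{Np^n}\otimes\zeta_{p^n}^{\otimes r}\big)\Big)_n .$$
The element $\phi(\nu)=c^2-c^{-2r}\sigma_{(c)}$ is invertible in $\mathbb Q[G]$.

**Lemma 6.1.** $D_F=\mathbb Z_p[G]\cdot\phi(\nu)^{-1}\mathbf z(r)$.

*Proof.* Let $e=\nu^{-1}\mathbf z$ be the basis of $\operatorname{Det}^{-1}_\Lambda C$ given by Theorem 5.3. Then $e\otimes1$ is a basis of $D_F$. We compute it one character at a time.

Let $\psi$ be a character of $G$, and put $\mathfrak r=\ker(\psi\circ\phi)$. By §6.1, the cohomology of $C$ over the residue field of $\mathfrak r$ is a line in degree $1$. Hence $C_{\Lambda_{\mathfrak r}}$ is represented by a free module of rank one in degree $1$.

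This identifies $\operatorname{Det}^{-1}C_{\Lambda_{\mathfrak r}}$ with $H^1(C)_{\mathfrak r}$, compatibly with every base change. The equality $\nu e=\mathbf z$ holds over the total ring of fractions, so it holds in the free module $H^1(C)_{\mathfrak r}$. Reducing modulo $\mathfrak r$ gives $\phi(\nu)(e\otimes1)=\mathbf z(r)$ on the $\psi$-component. ∎

### 6.3. Deninger's element

Let $(E,y)$ be a CM pair of modulus $(N)$ over a field $M\supset K$. Pulling back Beilinson's Eisenstein class from $Y_1(N)$ [KLZ1, Thm. 4.1.1] gives a class
$$\operatorname{Eis}(E,y)\in H^{2r+1}_{\mathcal M}(E^{2r},\mathbb Q(2r+1)).$$
Let $d$ be the discriminant of $K$. Deninger's Kronecker map is pull-back along $(1,\sqrt d)^r:E^r\to E^{2r}$, followed by push-forward to $\operatorname{Spec}M$. It sends $\operatorname{Eis}(E,y)$ to an element
$$\xi(E,y)\in H^1_{\mathcal M}(M,\mathbb Q(r+1))\subset K_{2r+1}(M)\otimes\mathbb Q .$$
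This construction is compatible with isomorphisms of pairs and with base change. We use two known formulas, each only up to a constant.

**The archimedean formula** (Beilinson and Deninger [De, §3]; see also [JL, §§3.2–3.3] and [KLZ1, §4.4]). Let $E=\mathbb C/L$. Put $A(L)=\operatorname{area}(\mathbb C/L)/\pi$ and $(y,\gamma)_L=\exp\big((y\bar\gamma-\bar y\gamma)/A(L)\big)$. Up to a non-zero factor depending only on $K$, $N$ and $r$, the number $\rho(\xi(E,y))$ equals
$$\mathcal E(L,y)=A(L)^{r+1}\sum_{0\ne\gamma\in L}\frac{(y,\gamma)_L}{|\gamma|^{2r+2}} .\tag{6.3}$$

**The $p$-adic formula** (Kings [Ki, Thm. 4.7.1]; see also [KLZ2, §4]). Let $M$ be a number field. The étale realisation $\operatorname{Eis}_p(E,y)$ lies in $H^1(M,\operatorname{TSym}^{2r}(V_pE)(1))$, where $\operatorname{TSym}$ denotes symmetric tensors. Up to a non-zero rational factor,
$$c^2\operatorname{Eis}_p(E,y)-c^{-2r}\operatorname{Eis}_p(E,cy)=\Big(\operatorname{Tr}_{[p^n]^{-1}(y)/M}\big(\theta(P)\otimes(NP)^{\otimes2r}\big)\Big)_n .\tag{6.4}$$
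Here $P$ is the tautological point of the finite étale $M$-scheme $[p^n]^{-1}(y)$, and $\theta(P)$ stands for its Kummer class modulo $p^n$.

On étale realisations, the Kronecker map is induced, up to sign, by $v^{\otimes2r}\mapsto\langle v,\sqrt d\,v\rangle^{\otimes r}$, where $\langle\ ,\ \rangle$ is the Weil pairing.

Now let $(E,\alpha)$ be the model of $(\mathbb C/N\mathcal O,1)$ over $F=K(N)$, and put $\xi=\xi(E,\alpha)$.

**Lemma 6.2.** *There is a scalar $\lambda_\infty\in\mathbb R^\times$ with $\eta_F=\lambda_\infty\,\xi$.*

*Proof.* Let $\mathfrak b$ be an integral ideal prime to $N$, and put $L=(N)\mathfrak b^{-1}$. By (2.1), the image of $\sigma_{\mathfrak b}\xi$ in $K_{2r+1}(\mathbb C)\otimes\mathbb Q$ is $\xi(\mathbb C/L,1)$.

The map $x\mapsto x\mathfrak b$ is a bijection from $1+L$ onto the set of integral ideals in the ray class of $\mathfrak b$. Also $A(L)=A(N\mathcal O)/\#(\mathcal O/\mathfrak b)$. Hence
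$$Z(s):=A(L)^s\sum_{x\in1+L}|x|^{-2s}=A(N\mathcal O)^s\,\zeta_N(s,\sigma_{\mathfrak b}).$$
For $\operatorname{Re}s<0$, the functional equation of this Epstein zeta function [We, Ch. VIII] reads
$$\Gamma(s)Z(s)=\Gamma(1-s)\,A(L)^{1-s}\sum_{0\ne\gamma\in L}(1,\gamma)_L\,|\gamma|^{2s-2}.$$
Letting $s\to-r$ gives $Z(-r)=0$ and
$$\zeta_N'(-r,\sigma_{\mathfrak b})=(-1)^r\,(r!)^2\,A(N\mathcal O)^r\,\mathcal E(L,1).$$
By (6.3), $\zeta'_N(-r,\sigma_{\mathfrak b})=\lambda_\infty\,\rho(\sigma_{\mathfrak b}\xi)$, with $\lambda_\infty\neq0$ independent of $\mathfrak b$. ∎

**Lemma 6.3.** *There is a scalar $\lambda_p\in\mathbb Q_p^\times$ with $\phi(\nu)^{-1}\mathbf z(r)=\lambda_p\operatorname{ch}(\xi)$.*

*Proof.* Apply the Kronecker map to (6.4) with $y=\alpha$. By (2.1), $(E,c\alpha)\cong(E,\alpha)^{\sigma_{(c)}}$. So the left side becomes
$$(c^2-c^{-2r}\sigma_{(c)})\operatorname{ch}(\xi)=\phi(\nu)\operatorname{ch}(\xi).$$

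For the right side, consider the point $\alpha_n=p^{-n}\in\mathbb C/N\mathcal O$. It lies in $[p^n]^{-1}(\alpha)$, generates $F_n$ over $F$, and satisfies $\theta(\alpha_n)=z_{Np^n}$. Since $p\mid N$, we have $[F_n:F]=p^{2n}$, which is the degree of $[p^n]^{-1}(\alpha)$. That scheme is therefore $\operatorname{Spec}F_n$, with tautological point $\alpha_n$.

The element $v=(N\alpha_n)_n$ generates $T_pE$ over $\mathcal O\otimes\mathbb Z_p$. So $v$ and $\sqrt d\,v$ form a $\mathbb Q_p$-basis of $V_pE$, and $\langle v,\sqrt d\,v\rangle=b\cdot(\zeta_{p^n})_n$ with $0\ne b\in\mathbb Z_p$. The right side of (6.4) thus becomes $\pm b^r\,\mathbf z(r)$. ∎

### 6.4. Determining the scalar

By Lemmas 6.1–6.3,
$$\eta_F=\lambda_\infty\,\xi,\qquad D_F=\mathbb Z_p[G]\cdot\lambda_p\operatorname{ch}(\xi).\tag{6.5}$$
Put $\xi_K=\mathrm N_{F/K}\,\xi\in K_{2r+1}(K)\otimes\mathbb Q$. By (6.2),
$$\eta_K=\lambda_\infty\,\xi_K,\qquad D_K=\mathbb Z_p\cdot\lambda_p\operatorname{ch}(\xi_K).$$
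In particular $\xi_K\ne0$.

Statement (6.1) holds for $K/K$. Its first half gives $\lambda_\infty\in\mathbb Q^\times$, and its second half gives $\lambda_\infty/\lambda_p\in\mathbb Z_p^\times$. Substituting in (6.5), we find that $\eta_F$ is rational and that $D_F=\mathbb Z_p[G]\cdot\operatorname{ch}(\eta_F)$.

This is (6.1) for $F$. Since $p$ was arbitrary, Theorem A holds for all $j<0$. ∎

## 7. Proof of Theorem A for $j=0$

At $j=0$ the descent involves trivial zeros, and it has been carried out for all primes by Bullach and Hofer. Their result [BH, Theorem B and §6] is that $\mathrm{ETNC}_p(F/K,0)$ holds if $p$ splits in $K$, and that it holds for non-split $p$ provided the $\mu$-invariant of the class groups in $FK_\infty/F$ vanishes. That hypothesis serves to establish the equivariant main conjecture; the other inputs to their descent [BH, Theorems A and C(b)] are unconditional.

Theorem B supplies the hypothesis for every $F$ and every $p$. This completes the proof of Theorem A. ∎
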